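\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{scproof}{\begin{proof}[Proof of Claim.]}{\end{proof}}

\DeclareMathOperator{\End}{{\sf End}}
\DeclareMathOperator{\Hom}{{\sf Hom}}
\DeclareMathOperator{\im}{{\sf im}}
\DeclareMathOperator{\diag}{{\sf diag}}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{\textnormal{(\roman{enumi})}}

\begin{document}

\title[Regular algebras and the Kurosh problem]{Finitely generated regular algebras and the Kurosh problem in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
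Three orthogonal projections of a separable Hilbert space are constructed which generate an infinite-dimensional simple $\ast$-algebra all of whose elements are algebraic. This algebra is $\ast$-regular and norm dense in the CAR algebra. Thus, the Kurosh problem has a negative answer for self-adjoint algebras of operators; this settles a question of Mori. The construction also yields, over every field, an infinite-dimensional simple, regular, algebraic algebra generated by three idempotents. Moreover, every regular algebra [regular $\ast$-algebra of bounded operators] of countable dimension embeds into one generated by three idempotents [projections].
\end{abstract}

\maketitle

\section{Introduction}

A representation of a $\ast$-regular ring within an inner product space lets each element act as an everywhere defined operator, the involution being the passage to the adjoint. Herrmann and Semenova have shown that such representations are governed by finite dimensions: the ring is a homomorphic image of a regular $\ast$-subring of an ultraproduct of endomorphism rings of finite-dimensional subspaces \cite[Theorem 10.1]{HS}. As long as the space may be incomplete, this leaves room for large examples, such as the rings of quotients of finite $AW^\ast$-algebras \cite{HS1}.

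The classical setting for representations is Hilbert space. There, the operators are bounded, and a $\ast$-algebra of bounded operators is regular if and only if each of its self-adjoint elements has finite spectrum. These algebras have been studied by Mori \cite{Mori} under the name of \emph{$R^\ast$-algebras}. Directed unions of finite-dimensional $C^\ast$-algebras are examples, and Mori asked whether there are any others \cite[Question 9.1]{Mori}. In other words: does completeness of the space turn approximation by finite dimensions into local finiteness?

This is the problem of Kurosh \cite{Kur}, whether finitely generated algebraic algebras are finite-dimensional, posed for self-adjoint algebras of operators. The known counterexamples to the general problem do not apply. The nil algebras of Golod \cite{Gol} admit no proper involution, and the primitive algebraic algebras of Bell and Small \cite{BS} are built from nil algebras. Infinite periodic groups do have faithful unitary representations, but by a theorem of Herstein a complex group algebra is algebraic only if the group is locally finite, cf. \cite[Chapter 2]{Pas}. A recent preprint \cite{OAI} gives a countable division ring which is algebraic, finitely generated, and infinite-dimensional over its center. Nothing of this kind can exist over $\mathbb{C}$ or over a finite field, where algebraic division algebras are commutative. An answer to Mori's question was proposed by Herrmann \cite{Her}. However, his algebra contains the unilateral shift $s$, and $1-s$ does not have closed range, so that the algebra is not regular. To our knowledge, this objection is due to Wehrung.

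The main purpose of this paper is to answer the question. We construct \emph{three projections in the CAR algebra which generate a dense, simple, $\ast$-regular algebra over which every square matrix is algebraic} (Theorem \ref{car}). Two projections never suffice. Finite generation turns out to impose no restriction on subalgebras: every $R^\ast$-algebra of countable dimension embeds into one generated by three projections (Theorem \ref{emb}). It also follows that tensor products of $R^\ast$-algebras need not be regular (Proposition \ref{tensor}), and that the subspace lattice of $\ell^2$ has a finitely generated, simple, atomless sublattice closed under orthogonals (Corollary \ref{lat}).

The algebraic part of the construction does not use positivity. Over \emph{every} field it gives an infinite-dimensional simple algebra, generated by three idempotents, which is regular and algebraic and remains so under all field extensions (Corollary \ref{simple}). Over finite or uncountable fields, we know of no earlier example of a finitely generated infinite-dimensional algebraic algebra which is simple, or of one which is regular.

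The method is as follows. Let $B$ be freely generated by three idempotents. We find surjections $B\to M_N(B)$ which make all elements of a prescribed finite-dimensional subspace regular, and pass to a direct limit. The three new generators are placed in widely separated degrees of an exterior algebra. Creation and annihilation operators connect these degrees, which gives surjectivity. But a small number of such operators cannot do so, and a single element of $B$ involves only a small number of them. The tools are classical: the canonical anticommutation relations, Higman's linearization \cite{Hig}, Naimark's dilation of a partition of unity, and the generation of matrix rings by three projections, which goes back to Davis \cite{Dav}. Neither the Golod--Shafarevich inequality nor \cite{OAI} is used.

Background on regular algebras is collected in Section 2, and the facts on exterior algebras in Section 3. The maps $B\to M_N(B)$ are defined in Section 4, and their effect on regularity is established in Section 5. The limit is formed in Section 6. Section 7 deals with Hilbert space and Section 8 with subspace lattices.

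\section{Regular algebras}

Throughout, $K$ is a field. Algebras are associative $K$-algebras, with unit unless stated otherwise. For a field $L\supseteq K$ and a $K$-space $A$ we put $A_L=A\otimes_KL$. A matrix $a$ over an algebra $A$, not necessarily square, is \emph{regular} if $axa=a$ for some matrix $x$ over $A$. The algebra $A$ is \emph{regular} if all its elements are, and \emph{algebraic} if each element is a root of a non-zero polynomial over $K$.

\begin{proposition}\label{reg}
\begin{enumerate}
\item All matrices over a regular algebra are regular. Regularity of algebras is inherited by homomorphic images, finite products, and matrix rings, and is preserved if a unit is adjoined.
\item Whether a matrix is regular is not affected by multiplying it with invertible matrices, by deleting zero rows or columns, or by replacing $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, where $d$ is invertible, with the Schur complement $a-bd^{-1}c$.
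\item If $A_{K(z)}$ is regular, $z$ an indeterminate, then $A$ is algebraic.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i) see \cite[Chapter 1]{Good}. In (ii), row and column operations transform the block matrix into $\diag(a-bd^{-1}c,\,d)$, and a block diagonal matrix is regular if and only if its blocks are.

(iii) Let $a\in A$. Clearing denominators and comparing lowest coefficients shows that $1-za$ is not a zero divisor in $A_{K(z)}$. Being regular, it is invertible. Hence $(1-za)b=f$ for some $b\in A[z]$ and $0\neq f=\sum_if_iz^i\in K[z]$. In $A[[z]]$ one gets $b=f\sum_nz^na^n$, whence $\sum_if_ia^{n-i}=0$ for large $n$.
\end{proof}

A \emph{projection} in a $\ast$-algebra is a self-adjoint idempotent, and a \emph{symmetry} is a self-adjoint element with square $1$. A regular $\ast$-algebra is \emph{$\ast$-regular} if $a^\ast a=0$ implies $a=0$; this is automatic for algebras of operators. In a $\ast$-regular algebra, every principal right ideal is generated by a projection. The following is taken from \cite{Mori}.

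\begin{proposition}\label{mori}
A $\ast$-algebra $R$ of bounded operators on a complex Hilbert space, possibly without unit, is regular if and only if all its self-adjoint elements have finite spectrum. In this case, $R$ is spanned by its projections.
\end{proposition}

\begin{proof}
Regular operators have closed range. Let $R$ be regular and $a=a^\ast\in R$. By Proposition \ref{reg}(i), $a-\lambda$ has closed range for all real $\lambda$. Thus every point of the spectrum of $a$ is isolated, and the spectrum is finite. The spectral projections for the non-zero eigenvalues are polynomials in $a$ without constant term. Conversely, if $a^\ast a$ has finite spectrum, choose a polynomial $q$ with $q(\lambda)=\lambda^{-1}$ on its non-zero eigenvalues. Then $x=q(a^\ast a)a^\ast$ satisfies $axa=a$.
\end{proof}

\section{Exterior algebras}\label{ext}

Fix an integer $\kappa\geq1$ and put $\nu=4\kappa+2$. Endow $K^\nu$ with the symmetric bilinear form for which the standard basis $x_1,\ldots,x_\nu$ is orthonormal. Let $U=\bigwedge K^\nu$, with its usual basis $x_I$, $I\subseteq\{1,\ldots,\nu\}$. For $x\in K^\nu$, let $\gamma(x)\in\End(U)$ be the sum of exterior multiplication by $x$ and contraction with $x$. The map $\gamma$ is linear. Each $\gamma_i=\gamma(x_i)$ sends $x_I$ to $\pm x_{I\triangle\{i\}}$, has a symmetric matrix, and satisfies $\gamma_i^2=1$.

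Let $p_1$, $p_2$, $p_3$ be the projections of $U$ onto its homogeneous components of degrees
\[
\delta_1=0,\qquad\delta_2=2\kappa+1,\qquad\delta_3=4\kappa+2.
\]
Since $\gamma_1$ changes the parity of degrees, $p_j\gamma_1p_j=0$.

\begin{lemma}\label{gap}
\begin{enumerate}
\item The algebra $\End(U)$ is generated by $\gamma_1,\ldots,\gamma_\nu$ and $p_1$.
\item For any field $L\supseteq K$ and any $\kappa$ vectors $y_1,\ldots,y_\kappa\in L^\nu$, there are orthogonal idempotents $q_1,q_2,q_3\in\End(U)_L$ with sum $1$ which commute with all $\gamma(y_i)$ and satisfy $q_jp_j=p_j=p_jq_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The projection $p_1$ is the matrix unit belonging to $x_\varnothing$. Multiplying it on both sides with products of the $\gamma_i$ gives all matrix units, up to sign.

(ii) The $y_i$ lie in a non-degenerate subspace $W$ of $L^\nu$ with $\dim W\leq2\kappa$, cf. \cite[Proposition 2.2]{HS}. Indeed, write their span as $W_0\oplus W_1$, where $W_1$ is its radical, and add vectors of $W_0^\perp$ dual to a basis of $W_1$. Then $L^\nu=W\oplus W^\perp$ and
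\[
\textstyle U_L=\bigoplus_{l,m}\ \bigwedge^lW\otimes\bigwedge^mW^\perp .
\]
For $y\in W$, contraction with $y$ annihilates $W^\perp$. Therefore $\gamma(y)$ acts on the first tensor factor only, and preserves $m$. Let $q_j$ be the projection onto the sum of the components with $\delta_j-2\kappa\leq m\leq\delta_j$. These three ranges are disjoint and cover $0,\ldots,\nu$. On the other hand, $p_j$ is the projection onto the sum of the components with $l+m=\delta_j$. Since $l\leq2\kappa$, these occur among the components defining $q_j$.
\end{proof}

\section{Matrix representations of free products}\label{free}

Let $S$ be a regular algebra, possibly without unit, spanned by a sequence $s_1,s_2,\ldots$. The algebra $S$ is needed only for the embedding theorems; for the counterexamples one takes $S=0$.

Let $C=Ke_3\oplus S$ arise from $S$ by adjoining a unit $e_3$. Let $B$ be the algebra freely generated by two idempotents $e_1$, $e_2$ and by $C$, where $e_3$ is not identified with the unit of $B$. Thus a homomorphism $B\to A$ is given by two idempotents of $A$ and a homomorphism $C\to A$ which need not preserve units. Sending $e_1$ and $e_2$ to $0$ shows that $C$ embeds into $B$. We use the following subalgebras of $B$:
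\begin{itemize}
\item $P$, generated by $e_1$ and $e_2$;
\item $B^{(n)}$, generated by $e_1,e_2,e_3,s_1,\ldots,s_n$, for $n\geq0$;
\item $C_1=K+Ke_1$, $C_2=K+Ke_2$, and $C_3=K+C$.
\end{itemize}
With $\kappa$ and $U$ as in Section \ref{ext}, put $E=\End(U)\otimes B$ and consider its subspace
\[
T=K+\sum_{i=1}^\nu K\gamma_i+\sum_{j=1}^3p_j\otimes C_j.
\]
We shall see that $T$ generates $E$. Nevertheless, small subsets of $T$ are harmless.

\begin{proposition}\label{small}
Let $L\supseteq K$ be a field such that $S_L$ is regular. Then every matrix which has at most $\kappa$ entries, all of them in $T_L$, is regular over $E_L$.
\end{proposition}

\begin{proof}
Each entry has the form $\lambda+\gamma(y)+\sum_jp_j\otimes b_j$ with $\lambda\in L$, $y\in L^\nu$, and $b_j\in(C_j)_L$. Apply Lemma \ref{gap}(ii) to the vectors $y$ which occur. Then all entries lie in the subalgebra
\[
\bigoplus_{j=1}^3\ q_j\End(U)_L\,q_j\otimes_L(C_j)_L
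\]
of $E_L$. This is a product of matrix rings over the regular algebras $(C_j)_L$. Hence Proposition \ref{reg}(i) applies.
\end{proof}

\begin{definition}\label{adm}
Let $n\geq0$ and $E'=\End(U)\otimes B^{(n)}$. An \emph{admissible system} for $\kappa$ and $n$ consists of the following data, indexed by $\alpha=1,\ldots,r$:
\begin{enumerate}
\item elements $c_\alpha\in T$ which generate $E'$ and are invertible in $E'$, such that $\sum_\alpha c_\alpha=1$ and $c_1$ is a scalar;
\item pairwise non-isomorphic finite-dimensional simple $P$-modules $D_\alpha$, with vectors $d_\alpha\in D_\alpha$ and linear forms $d'_\alpha$ on $D_\alpha$ such that $d'_\alpha d_\alpha=1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{exist}
Admissible systems exist for all $\kappa$ and $n$.
\end{lemma}

\begin{proof}
Consider the elements
\[
p_1\otimes1,\qquad p_j\otimes e_j\ \ (j=1,2,3),\qquad p_3\otimes s_i\ \ (i\leq n).\tag{1}
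\]
Together with the $\gamma_i$ they generate $E'$, by Lemma \ref{gap}(i) and because $\End(U)$ is simple. If $q$ is one of them, then $(\gamma_1q)^2=0$, so that $\gamma_1+q=\gamma_1(1+\gamma_1q)$ is invertible in $E'$. Let $c_1=1$, and let the other $c_\alpha$ consist of a pair $g$, $-g$ for each $g$ of the form $\gamma_i$ or $\gamma_1+q$.

Next, choose distinct monic irreducible polynomials $\pi_\alpha\in K[z]$ other than $z$ and $z-1$. Let $\tau$ be the class of $z$ in the field $F=K[z]/(\pi_\alpha)$. Let $e_1$ and $e_2$ act on $D_\alpha=F^2$ as the idempotent matrices
\[
\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\begin{pmatrix}\tau&1\\\tau(1-\tau)&1-\tau\end{pmatrix}.
\]
These generate $M_2(F)$, whence $D_\alpha$ is simple. The module determines $\pi_\alpha$, this being the minimal polynomial of $e_1e_2e_1$ on $e_1D_\alpha$. The choice of $d_\alpha$ and $d'_\alpha$ is arbitrary.
\end{proof}

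Given an admissible system, put $D=\bigoplus_\alpha D_\alpha$ and $N=2^\nu\dim D$. Choosing bases in the $D_\alpha$, we identify $\End(D)\otimes E$ with the matrices of size $\dim D$ over $E$, and with $M_N(B)$. Consider the column $X$ and the row $Y$ over $E$ whose $\alpha$-th blocks are
\[
X_\alpha=d_\alpha\otimes1,\qquad Y_\alpha=d'_\alpha\otimes c_\alpha .
\]
Then $YX=\sum_\alpha c_\alpha=1$. Moreover,
\[
\iota\colon C\to E,\qquad\iota(\lambda e_3+s)=\lambda+p_3\otimes s\quad(\lambda\in K,\ s\in S)
\]
is a homomorphism with values in $T$. Hence there is a unique homomorphism $\phi\colon B\to M_N(B)$ such that $P$ acts on $D$ through the given modules, and trivially on the factor $E$, and such that
\[
\phi(y)=X\iota(y)Y\quad\text{for all}\ y\in C.
\]

\begin{proposition}\label{onto}
\begin{enumerate}
\item One has $\phi(B^{(0)})=M_N(B^{(n)})$, and $\phi(B^{(l)})\subseteq M_N(B^{(l)})$ for all $l\geq n$.
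\item For any $s\in S$, the ideal of $M_N(B)$ generated by $\phi(s)$ contains $M_N(BsB)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The inclusions `$\subseteq$' are clear from the definition. Let $G=\phi(B^{(0)})$. The annihilators of the $D_\alpha$ are distinct maximal ideals of $P$. By the Chinese Remainder Theorem, $G$ contains the image of $P$ in each single block $\End(D_\alpha)$. Both $D_\alpha$ and its dual are simple, hence generated by $d_\alpha$ and $d'_\alpha$, respectively. The $(\alpha,\beta)$-block of $\phi(e_3)$ is $d_\alpha d'_\beta\otimes c_\beta$. Multiplying $\phi(e_3)$ on both sides with elements of $\phi(P)$ and adding, we obtain
\[
\Hom(D_\beta,D_\alpha)\otimes c_\beta\subseteq G\quad\text{for all}\ \alpha,\beta.
\]
Since $c_1$ is a non-zero scalar, $G$ contains $\Hom(D_1,D_\beta)\otimes1$. Forming products, $G$ contains $\End(D_1)\otimes c_\beta$ for all $\beta$, and thus $\End(D_1)\otimes E'$. As $c_\beta$ is invertible in $E'$, it follows that $G$ contains $\Hom(D_\beta,D_1)\otimes E'$, and then $\Hom(D_\beta,D_\alpha)\otimes E'$ for all $\alpha$, $\beta$.

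(ii) This follows from $Y\phi(s)X=p_3\otimes s$.
\end{proof}

\section{Reduction to small matrices}

Let $L\supseteq K$ be a field. A \emph{monomial of weight $q\geq0$} in $B_L$ is an expression
\[
b_0y_1b_1\cdots y_qb_q\quad\text{with}\ b_i\in P_L,\ y_i\in C.
\]
A matrix over $B_L$ has \emph{weight at most $k$} if its entries can be written as sums of monomials whose weights, added up over the whole matrix, total at most $k$. We extend $\phi$ linearly to $B_L$ and apply it to matrices entry by entry.

The point of the next theorem is that the bound on $\kappa$ does not involve $r$, although $r$ grows with $\kappa$.

\begin{theorem}\label{reduce}
Let $\phi$ arise from an admissible system with $\kappa\geq4k^2$, and let $S_L$ be regular. Then $\phi(a)$ is regular for every matrix $a$ over $B_L$ of weight at most $k$.
\end{theorem}

\begin{proof}
Fix a way of writing $a$ in terms of monomials. We may assume that the total weight is exactly $k$. Matrices over $L$ are called \emph{scalar}, and are regarded as matrices over $E_L$. We regard $\phi(a)$ as a matrix over $E_L$, too.

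\begin{claim}\label{c1}
The matrix $\phi(a)$ is a Schur complement in a matrix over $E_L$ which, after reordering rows and columns, has the form
\[
M=\begin{pmatrix}
f_1&&0&g_1\\
&\ddots&&\vdots\\
0&&f_r&g_r\\
g'_1c_1&\cdots&g'_rc_r&Z
\end{pmatrix},
\]
where the $f_\alpha$, $g_\alpha$, $g'_\alpha$ are scalar and $Z\in M_{2k}(T_L)$.
\end{claim}

\begin{scproof}
Let $a_0$ collect the monomials of weight $0$. Number the occurrences of factors from $C$ as $y_1,\ldots,y_k$, those within one monomial consecutively from left to right, and put $y=\diag(y_1,\ldots,y_k)$. Define matrices $u$, $t$, $w$ over $P_L$ as follows. For a monomial $b_0y_{i+1}b_1\cdots y_{i+q}b_q$ with $q\geq1$ in position $(l,m)$ of $a$, let
\[
u_{l,i+1}=b_0,\qquad t_{i+j,i+j+1}=b_j\ \ (0<j<q),\qquad w_{i+q,m}=b_q.
\]
All other entries are $0$. Then $t$ is a strictly upper triangular $k\times k$ matrix, and
\[
a=a_0+uy(1-ty)^{-1}w.
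\]

Denote images under $\phi$ by bars, and write $X$ and $Y$ also for the block diagonal matrices with $k$ copies of $X$ and $Y$. Then $\bar y=X\hat yY$, where $\hat y=\diag(\iota(y_1),\ldots,\iota(y_k))$. The $k\times k$ matrix $\hat t=Y\bar tX$ is strictly upper triangular, and expanding the finite geometric series gives
\[
\phi(a)=\bar a_0+\bar uX\hat y\,(1-\hat t\hat y)^{-1}Y\bar w.
\]
Consider
\[
M=\begin{pmatrix}\bar a_0&\bar uX&0\\Y\bar w&\hat t&-1\\0&1&-\hat y\end{pmatrix}.
\]
Its lower right $2k\times2k$ block $Z$ is invertible, since $1-\hat t\hat y$ is. The upper left block of $Z^{-1}$ is $-\hat y(1-\hat t\hat y)^{-1}$. Thus the Schur complement of $Z$ is $\phi(a)$.

Now, $\phi(P_L)$ consists of scalar matrices which respect the decomposition $D=\bigoplus_\alpha D_\alpha$. Therefore $\bar a_0$ is scalar and block diagonal with respect to $\alpha$, the matrix $\bar uX$ is scalar, and the $\alpha$-th block of $Y\bar w$ is a scalar matrix times $c_\alpha$. Finally, the entries of $\hat t$ are linear combinations of the $c_\alpha$. Hence all entries of $Z$ lie in $T_L$.
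\end{scproof}

\begin{claim}\label{c2}
Every matrix $M$ of the form described in Claim \ref{c1} is regular.
\end{claim}

\begin{scproof}
We use the operations of Proposition \ref{reg}(ii). By scalar row and column operations within the $\alpha$-th block we may assume that $f_\alpha=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$; this preserves the form of $M$. Pass to the Schur complement of the identity parts of all $f_\alpha$. This deletes the corresponding rows and columns and changes $Z$ by a sum of scalar matrices times the $c_\alpha$. The other entries are unchanged. We arrive at a matrix of the same form with all $f_\alpha=0$.

Now multiply the columns of the $\alpha$-th block on the right by $c_\alpha^{-1}$. The result is
\[
\begin{pmatrix}0&g\\g'&Z'\end{pmatrix}\quad\text{with}\ g,\ g'\ \text{scalar and}\ Z'\in M_{2k}(T_L).
\]
Scalar row and column operations bring both $g$ and $g'$ into the form $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and keep the entries of $Z'$ within $T_L$. After deleting zero rows and columns, we have
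\[
\begin{pmatrix}0&1&0\\1&Z_{11}&Z_{12}\\0&Z_{21}&Z_{22}\end{pmatrix}.
\]
The upper left $2\times2$ block is invertible, with Schur complement $Z_{22}$. This matrix has at most $4k^2\leq\kappa$ entries, all in $T_L$. It is regular by Proposition \ref{small}.
\end{scproof}

\noindent
The theorem follows from Claims \ref{c1}--\ref{c2} and Proposition \ref{reg}(ii).
\end{proof}

\begin{remark}\label{conj}
Proposition \ref{onto} and Theorem \ref{reduce} remain valid if $\phi$ is followed by conjugation with an invertible element of $M_N(B^{(n)})$.
\end{remark}

\section{Finitely generated regular algebras}\label{limit}

\begin{theorem}\label{main}
Every regular $K$-algebra $S$ of at most countable dimension, possibly without unit, embeds into an algebra $R$ with the following properties.
\begin{enumerate}
\item $R$ is generated by three idempotents.
\item $R$ contains $M_m(K)$, with the same unit, for arbitrarily large $m$.
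\item $R_L$ is regular for every field $L\supseteq K$ such that $S_L$ is regular. In particular, $R$ is regular.
\end{enumerate}
The embedding is not required to preserve units.
\end{theorem}

\begin{proof}
We define algebras $A_n=M_{m_n}(B)$ and homomorphisms $A_n\to A_{n+1}$, starting with $A_1=B$. Suppose that $A_1\to\cdots\to A_n$ has been constructed. There are finitely many words of length at most $n$ in $e_1,e_2,e_3\in A_1$. Let $k_n\geq1$ be such that their images in $A_n$ have weights adding up to at most $k_n$. Then, for any field $L\supseteq K$, the image of any $L$-linear combination of these words has weight at most $k_n$.

Choose an admissible system for $\kappa=4k_n^2$ and $n$. Let $\phi_n\colon B\to M_{N_n}(B)$ be the associated homomorphism, or a conjugate of it as in Remark \ref{conj}. Put $m_{n+1}=m_nN_n$, and let $A_n\to A_{n+1}$ be given by applying $\phi_n$ to the entries. Let $R$ be the direct limit. Then (ii) is clear.

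(i) By Proposition \ref{onto}(i) and induction, the image of $B^{(0)}\subseteq A_1$ in $A_{n+1}$ is $M_{m_{n+1}}(B^{(n)})$. Any element of any $A_j$ lies in $M_{m_j}(B^{(n)})$ for some $n\geq j$. By the same proposition, its image in $A_{n+1}$ lies in $M_{m_{n+1}}(B^{(n)})$. Thus $R$ is generated by the images of $e_1,e_2,e_3\in A_1$.

(iii) By (i), each element of $R_L$ is the image of a linear combination of words of length at most $n$, for some $n$. This combination becomes regular in $(A_{n+1})_L$, by Theorem \ref{reduce}.

Finally, let $0\neq s\in S\subseteq A_1$. By Proposition \ref{onto}(ii) and induction, the image of $s$ in $A_n$ generates an ideal containing $M_{m_n}(BsB)$. In particular, this image is not $0$. Hence $S$ embeds into $R$.
\end{proof}

\begin{corollary}\label{simple}
Over every field $K$ there is an infinite-dimensional simple algebra $R$, generated by three idempotents, such that $M_q(R_L)$ is regular and algebraic over $L$ for all $q\geq1$ and all fields $L\supseteq K$.
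\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $S=0$ and factor by a maximal ideal. Properties (i)--(iii) are inherited, and (ii) forces infinite dimension. The algebras $M_q(R_L)$ and $M_q(R_L)\otimes_LL(z)=M_q(R_{L(z)})$ are regular. Now apply Proposition \ref{reg}(iii).
\end{proof}

For $K=\mathbb{F}_p$, this is an infinite simple regular ring which is finitely generated as a ring, and in which every element has only finitely many distinct powers.

The number three is best possible. An algebra generated by idempotents $e$, $f$ is spanned by the elements $(ef)^i$, $(ef)^ie$, $f(ef)^i$, $f(ef)^ie$, $i\geq0$. It is finite-dimensional as soon as $ef$ is algebraic.

\section{Representations in Hilbert space}

In this section, either $K=\mathbb{Q}$ and $S=0$, or $K=\mathbb{C}$ and $S$ is a regular $\ast$-algebra of bounded operators of at most countable dimension. By Proposition \ref{mori}, we may choose the $s_i$ to be projections. The algebra $B$ carries the involution which extends that of $S$ and fixes $e_1$, $e_2$, $e_3$. On matrix rings, including $\End(U)$, we use the $\ast$-transpose. Then $\iota$ is a $\ast$-homomorphism.

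\begin{lemma}\label{star}
For all $\kappa$ and $n$ there is an admissible system such that $N$ is a power of $2$ and $\phi$ has a conjugate $\psi$, as in Remark \ref{conj}, which is a $\ast$-homomorphism.

If $S=0$, the following can be achieved, in addition. For a triple $h=(h_1,h_2,h_3)$ of projections in a unital $C^\ast$-algebra $\mathcal{A}$, let $\Psi(h)$ be the triple of projections in $M_N(\mathcal{A})$ obtained from $\psi(e_1)$, $\psi(e_2)$, $\psi(e_3)$ by substituting $h_j$ for $e_j$. Then, in the maximum norm,
\[
\|\Psi(h)-\Psi(h')\|\leq\tfrac12\|h-h'\|.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ range over the $\gamma_i$ and the elements $1-2q$, with $q$ as in (1). These are symmetries in $T$ which generate $E'$. Let the family $v_1,\ldots,v_r$ consist of the two elements $1\pm\frac12\sigma$ for each $\sigma$, and of copies of $1$. We arrange that $v_1=1$ and that $r\geq128$ is a power of $2$. We have
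\[
(1+\tfrac12\sigma)(1-\tfrac12\sigma)=\tfrac34,\qquad(1\pm\tfrac12\sigma)^2=\tfrac54\pm\sigma.
\]
Hence the $v_\alpha$ are invertible in $E'$, and $c=\sum_\alpha v_\alpha^2$ is a rational number with $c\geq r$. The elements $c_\alpha=c^{-1}v_\alpha^2$ satisfy Definition \ref{adm}(i).

Let $e_1$ and $e_2$ act on $D_\alpha=K^2$ as the orthogonal projections onto the lines spanned by $d=(1,0)^t$ and by $(1,\alpha)^t$, respectively. These modules are simple. They are pairwise non-isomorphic, since $e_1e_2$ has trace $(1+\alpha^2)^{-1}$ on $D_\alpha$. Put $d_\alpha=d$ and $d'_\alpha=d^t$. Then $N=2^{\nu+1}r$.

Let $\psi$ be $\phi$ followed by conjugation with the block diagonal matrix having blocks $1\otimes v_\alpha$. Then $\psi$ agrees with $\phi$ on $P$. With the column $V=(d\otimes v_\alpha)_\alpha$, one has
\[
V^\ast V=c,\qquad\psi(y)=c^{-1}V\iota(y)V^\ast\quad\text{for all}\ y\in C.
\]
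Thus $\psi$ is a $\ast$-homomorphism.

Now let $S=0$. The first two components of $\Psi(h)$ are constant. The third one is $W(h)W(h)^\ast$, where $W(h)=c^{-1/2}V(h)$ is an isometry. Only six of the $v_\alpha$ depend on $h$, namely $1\pm(\frac12-p_j\otimes h_j)$. Therefore
\[
\|W(h)-W(h')\|\leq(6/c)^{1/2}\|h-h'\|\leq\tfrac14\|h-h'\|,
\]
and the estimate follows.
\end{proof}

Recall that the \emph{CAR algebra} is the $C^\ast$-tensor product of countably many copies of $M_2(\mathbb{C})$. It is simple and acts faithfully on $\ell^2$.

\begin{theorem}\label{car}
The CAR algebra contains three projections which generate a unital $\ast$-algebra $R$ over $\mathbb{C}$ such that
\begin{enumerate}
\item $R$ is norm dense, in particular infinite-dimensional;
\item every square matrix over $R$ is algebraic, and so has finite spectrum;
\item $R$ is simple and $\ast$-regular.
\end{enumerate}
The $\mathbb{Q}$-algebra $R_0$ generated by the same projections is simple and $\ast$-regular, too.
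\end{theorem}

\begin{proof}
Carry out the construction of Theorem \ref{main} with $K=\mathbb{Q}$ and $S=0$, using the $\ast$-homomorphisms of Lemma \ref{star}. Let $\Psi_n$ be the map on triples which belongs to the $n$-th step. Form the $C^\ast$-tensor products
\[
\mathcal{A}_n=\bigotimes_{i\geq n}M_{N_i}(\mathbb{C}),\quad\text{so that}\quad\mathcal{A}_n=M_{N_n}(\mathcal{A}_{n+1}).
\]
As all $N_i$ are powers of $2$, $\mathcal{A}_1$ is the CAR algebra. By Lemma \ref{star}, the limits
\[
h^{(n)}=\lim_{l\to\infty}\Psi_n\Psi_{n+1}\cdots\Psi_l(0,0,0)
\]
exist. They are triples of projections in $\mathcal{A}_n$ and satisfy $h^{(n)}=\Psi_n(h^{(n+1)})$. Consequently, substituting $h^{(n)}$ for $(e_1,e_2,e_3)$ gives compatible $\ast$-homomorphisms
\[
A_n=M_{m_n}(B)\to M_{m_n}(\mathcal{A}_n)=\mathcal{A}_1 .
\]
Let $R_0$ be the image of the direct limit, and $R=\mathbb{C}R_0$. By Theorem \ref{main}(i), both are generated by the three projections $h^{(1)}$. Since $R$ contains all $M_{m_n}(\mathbb{C})$, it is dense. By Theorem \ref{main}(iii), the algebras $R_0$, $R$, and $R\otimes_{\mathbb{C}}\mathbb{C}(z)$ are regular. Now (ii) follows from Proposition \ref{reg}(i),(iii).

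Let $I\neq0$ be an ideal of $R$. Its closure is an ideal of $\mathcal{A}_1$, hence all of $\mathcal{A}_1$. So $I$ contains an element which is invertible in $\mathcal{A}_1$. This element is algebraic, whence its inverse is in $R$ and $I=R$.

If $I\neq0$ is an ideal of $R_0$, it follows that $1=\sum_i\lambda_ia_i$ for suitable $\lambda_i\in\mathbb{C}$ and $a_i\in I$. By regularity, $\sum_ia_iR_0=eR_0$ for some idempotent $e\in I$. Then $ea_i=a_i$ for all $i$, whence $e=1$.
\end{proof}

Thus $R$ is an $R^\ast$-algebra which is not locally finite-dimensional. It has the same norm closure as the ultramatricial algebra $\bigcup_nM_{2^n}(\mathbb{C})$.

\begin{theorem}\label{emb}
Every regular $\ast$-algebra $S$ of bounded operators, of at most countable dimension, embeds as a $\ast$-algebra into a regular $\ast$-algebra of bounded operators on a separable Hilbert space which is generated by three projections.
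\end{theorem}

\begin{proof}
Carry out the construction of Theorem \ref{main} with $K=\mathbb{C}$, using the $\ast$-homomorphisms of Lemma \ref{star}. Being generated by projections, $B$ has an enveloping $C^\ast$-algebra $\mathcal{B}$. The map $S\to\mathcal{B}$ is injective: the given representation of $S$ extends to $B$, with $e_1,e_2\mapsto0$ and $e_3\mapsto1$. The connecting maps extend to unital $\ast$-homomorphisms $M_{m_n}(\mathcal{B})\to M_{m_{n+1}}(\mathcal{B})$. Their $C^\ast$-inductive limit $\mathcal{A}$ is separable, hence acts faithfully on a separable Hilbert space. The image in $\mathcal{A}$ of the algebraic limit is regular and generated by three projections, by Theorem \ref{main}.

Let $s\neq0$ be a projection of $S$. By Proposition \ref{onto}(ii), its image in $M_{m_n}(\mathcal{B})$ generates an ideal containing $s\cdot1$. This image is therefore a non-zero projection and has norm $1$. So the image of $s$ in $\mathcal{A}$ has norm $1$, too. Every non-zero ideal of $S$ contains a non-zero projection, whence $S\to\mathcal{A}$ is injective.
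\end{proof}

It is easy to say which additional hypothesis does force local finiteness. The argument adapts Herstein's use of positivity for group algebras. If $R$ acts on $H$, let $\overline{R}$ denote the conjugate algebra, acting on $\overline{H}$.

\begin{proposition}\label{tensor}
A regular unital $\ast$-algebra $R$ of bounded operators is locally finite-dimensional if and only if the algebraic tensor product $R\otimes\overline{R}$ is regular. In particular, the class of $R^\ast$-algebras is not closed under tensor products.
\end{proposition}

\begin{proof}
If $R$ is a directed union of finite-dimensional $C^\ast$-algebras, then so is $R\otimes\overline{R}$. Conversely, let $R\otimes\overline{R}$ be regular, and let $h_1,\ldots,h_l\in R$ be self-adjoint. By Proposition \ref{mori}, applied on $H\otimes\overline{H}$, the element
\[
a=1\otimes1+\sum_jh_j\otimes\overline{h_j}
\]
is algebraic. Hence all its powers lie in $F\otimes\overline{F}$ for some finite-dimensional subspace $F$ of $R$. Now $a^n=\sum_w\mu_w\,w\otimes\overline{w}$, where $w$ ranges over the words of length at most $n$ in the $h_j$, and all $\mu_w>0$. For any linear form $f$ on $R$ vanishing on $F$, we get
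\[
0=(f\otimes\overline{f})(a^n)=\sum_w\mu_w|f(w)|^2 .
\]
Thus all words lie in $F$. The last statement follows from Theorem \ref{car}.
\end{proof}

\begin{remark}
The algebra of Theorem \ref{car} has an approximately finite-dimensional norm closure. We do not know whether this holds for every $R^\ast$-algebra of countable dimension.
\end{remark}

\section{Subspace lattices}

Following \cite{HS}, let $\mathbb{L}(R)$ denote the modular ortholattice of principal right ideals of a $\ast$-regular ring $R$. For an inner product space $H$, let $\mathbb{L}(H)$ denote the lattice of all linear subspaces, with the operation of taking orthogonals. A faithful representation of $R$ in $H$ induces an embedding $aR\mapsto\im a$ of $\mathbb{L}(R)$ into $\mathbb{L}(H)$ \cite[Proposition 7.8]{HS}. In particular, joins are represented by algebraic sums, not by their closures.

\begin{corollary}\label{lat}
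There is a simple atomless modular ortholattice, finitely generated as a lattice, which has a faithful representation by closed subspaces of $\ell^2$.
\end{corollary}

\begin{proof}
Take $\mathbb{L}(R_0)$ with $R_0$ as in Theorem \ref{car}. The ranges of the elements of $R_0$ are closed. The lattice is simple, since its congruences correspond to the ideals of $R_0$, cf. \cite{Weh}. If it had an atom, then the simple ring $R_0$ would be artinian. This is impossible, since $R_0$ contains $M_m(\mathbb{Q})$ for arbitrarily large $m$.

By construction, $R_0=M_m(A)$, where $m=N_1\geq4$ and $A$ is the regular $\mathbb{Q}$-algebra generated by the triple $h^{(2)}$. Thus $\mathbb{L}(R_0)$ is isomorphic to the lattice of finitely generated submodules of the right module $A^m$. Let $\varepsilon_1,\ldots,\varepsilon_m$ be the standard basis and $\Gamma_{ij}(a)=(\varepsilon_i-\varepsilon_ja)A$. Consider the sublattice $\mathcal{L}$ generated by the $\varepsilon_iA$, the $\Gamma_{ij}(1)$, and the $\Gamma_{12}(a)$ for the three generators $a$ of $A$.

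By von Neumann's formulas for the ring of a frame \cite[Part II]{vN}, the condition $\Gamma_{ij}(a)\in\mathcal{L}$ does not depend on $i\neq j$, and defines a subring of $A$ which is closed under existing inverses. This subring contains $\mathbb{Q}$ and the generators, so it is $A$. Hence $\mathcal{L}$ contains all modules
\begin{align*}
\varepsilon_iaA&=\bigl(\Gamma_{ji}(a)+\varepsilon_jA\bigr)\cap\varepsilon_iA,\\
\Bigl(\varepsilon_i-\sum_{j\neq i}\varepsilon_ja_j\Bigr)A&=\bigcap_{j\neq i}\Bigl(\Gamma_{ij}(a_j)+\sum_{l\neq i,j}\varepsilon_lA\Bigr).
\end{align*}
Since $A$ is regular, elimination shows that each finitely generated submodule of $A^m$ is a finite sum of modules
\[
\Bigl(\varepsilon_i-\sum_{j<i}\varepsilon_ja_j\Bigr)eA=\Bigl(\varepsilon_i-\sum_{j<i}\varepsilon_ja_j\Bigr)A\ \cap\ \Bigl(\varepsilon_ieA+\sum_{j<i}\varepsilon_jA\Bigr)
\]
with $e$ idempotent. All of these belong to $\mathcal{L}$.
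\end{proof}

\end{document}
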